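# Lacunary maximal operators near $L^1$ under Fourier decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximal operator formed from the dyadic dilates of a compactly supported measure on $\mathbb R^d$ is bounded on $L^p$, $p>1$, whenever the Fourier transform of the measure is $O(|\xi|^{-a})$ for some $a>0$. We determine what this hypothesis gives at $p=1$. It implies weak type $(1,1)$ if and only if $a>d/2$. The best possible conclusion is weak type $L\log L$ when $a<d/2$, and weak type $L\log\log L$ when $a=d/2$. We apply the method to almost everywhere convergence, to a $C^2$ convex curve for which even the Hardy space endpoint bound fails, and to symmetric convex bodies, for which we show that the $O(\log d)$ lacunary bound is attained.

## 1. Introduction

We study averages of a function over the dyadic dilates of a fixed measure. Let $\sigma$ be a compactly supported Borel probability measure on $\mathbb R^d$, and set
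$$
A_jf(x)=\int f(x-2^jy)\,d\sigma(y),\qquad Mf(x)=\sup_{j\in\mathbb Z}|A_jf(x)|. \tag{1}
$$
Our only assumption on $\sigma$ is that $\hat\sigma(\xi)=\int e^{-2\pi i\xi\cdot y}d\sigma(y)$ decays polynomially. That is, for some $a>0$,
$$
|\hat\sigma(\xi)|\le C(1+|\xi|)^{-a}\qquad\text{for all }\xi\in\mathbb R^d. \tag{2}
$$

Throughout, $\omega:[0,\infty)\to[1,\infty)$ is a nondecreasing function. We say that $M$ has *weak type* $\omega$ if there is a constant $C$ such that
$$
|\{Mf>C\}|\le C\int f\,\omega(f)\qquad\text{for all Borel }f\ge0. \tag{3}
$$
Since $M$ is homogeneous, $\omega=1$ gives the usual weak type $(1,1)$ inequality, and $\omega(t)=\log(e+t)$ gives weak type $L\log L$.

By a theorem of Duoandikoetxea and Rubio de Francia (1986), condition (2) makes $M$ bounded on $L^p$ for every $p>1$. The endpoint question is whether (2) also gives weak type $(1,1)$; see Seeger and Wright (2011) for an account of the endpoint problems for this class of operators. To our knowledge, no measure satisfying (2) was known for which weak type $(1,1)$ fails.

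We show that it can fail, and we find its exact replacement for every $a$ and $d$. Define
$$
\omega_a(t)=\begin{cases}\log(e+t),&0<a<d/2,\\ \log\log(e^e+t),&a=d/2,\\ 1,&a>d/2.\end{cases}
$$
Under (2), $M$ always has weak type $\omega_a$. If $\omega(t)/\omega_a(t)\to0$ as $t\to\infty$, there is a measure satisfying (2) for which $M$ does not have weak type $\omega$.

The question comes from averages over curved surfaces. The model is surface measure on the sphere, which satisfies (2) with $a=(d-1)/2$. Christ (1988) showed that its lacunary maximal operator maps the Hardy space $H^1$ to $L^{1,\infty}$. Oberlin (1996) and Seeger and Wright (2011) extended this to measures whose regularity matches the dimension of their support. Seeger, Tao and Wright (2004) proved weak type $L\log\log L$ for smooth hypersurfaces satisfying a curvature condition. For spheres, Cladek and Krause (2024) lowered this to slightly more than $L\log\log\log L$.

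Our results do not decide weak type $(1,1)$ for the sphere. They show that its Fourier decay alone cannot give anything better than $L\log L$. They also show that both the $H^1$ bound and the $L\log\log L$ bound can fail for arclength on a $C^2$ convex curve with polynomial decay.

The idea behind our counterexamples comes from adaptive hypothesis testing. Armstrong (2015), drawing on Lepski and Tsybakov (2000), bounds the power of any test by placing about $\log n$ alternatives at dyadic scales and calibrating them to be equally strong. Their likelihood ratios are nearly uncorrelated, so the second moment of their average is under control. We read $A_jf$, for periodic $f\ge 0$ of mean one, as the likelihood ratio of an alternative at scale $2^j$. We build $\sigma$ so that $J$ of these are each of size $J$ on an event of probability about $1/J$, with the events uncorrelated. The same second moment calculation then shows that $Mf$ is of size $J$ on a set of positive density. The function $\omega_a$ records how concentrated $f$ must be to carry $J$ such scales.

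Some of the other ingredients also have precedents. Naor and Tao (2010) obtain lower bounds on metric measure spaces by spreading one mass over many disjoint sets of equal size. Periodic test functions are used by Aldaz (2011) and Aubrun (2009) for cubes, and by Buczolich and Mauldin (2010) for discrete averages along the squares. Convex curves adapted to a lattice go back to Jarník (1926).

## 2. Results

We begin with the impossibility result. The proofs are collected in Section 4.

**Theorem 2.1.** *Let $d\ge1$ and $0<a\le d/2$, and suppose that $\omega(t)/\omega_a(t)\to0$ as $t\to\infty$. There is a compactly supported, absolutely continuous probability measure $\sigma$ on $\mathbb R^d$ that satisfies (2) and for which $M$ does not have weak type $\omega$. In particular, $M$ is not of weak type $(1,1)$.*

The next theorem shows that the rates $\omega_a$ are attained.

**Theorem 2.2.** *If $\sigma$ satisfies (2), then $M$ has weak type $\omega_a$.*

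For $a>d/2$, Theorem 2.2 is contained in classical Calderón–Zygmund theory; see Zó (1976). For $a\le d/2$, it follows the scheme of Seeger, Tao and Wright (2004), in which the number of scales estimated in $L^1$ depends on the height of $f$. We include one short proof that covers all three cases. The main contribution is Theorem 2.1.

The iterated logarithm arises as follows. To serve $J$ scales at once, our measure contains a factor of period $2^{-J}$ whose squared $L^2$ norm is of order $J$. When $a<d/2$, condition (2) leaves room for this factor at frequencies below $2^{CJ}$. When $a=d/2$, it allows a squared $L^2$ norm of only $O(2^{-Jd})$ in each dyadic frequency shell. Exponentially many shells are then needed, so the top frequency is doubly exponential in $J$.

## 3. Applications and extensions

### 3.1. Almost everywhere convergence

The two theorems determine the integrability under which (2) guarantees a differentiation theorem.

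**Corollary 3.1.** *If $\sigma$ satisfies (2) and $\int|f|\,\omega_a(|f|)<\infty$, then $A_jf\to f$ almost everywhere as $j\to-\infty$. For $\omega$ and $\sigma$ as in Theorem 2.1, there is an $f\ge0$ with $\int f\,\omega(f)<\infty$ such that*
$$
\limsup_{j\to-\infty}A_jf(x)=\infty\qquad\text{for almost every }x\in[0,1]^d.
$$

### 3.2. Convex curves

The measures in Theorem 2.1 have rough densities. The same obstruction occurs for arclength on a convex curve.

**Theorem 3.1.** *Suppose that $\omega(t)/\log t\to0$. There is a closed, strictly convex $C^2$ curve in $\mathbb R^2$ that encloses the origin and is $C^\infty$ with positive curvature except at one point, whose normalized arclength measure has the following properties.*

1. *It satisfies (2) for every $a<1/3$.*
2. *$M$ does not have weak type $\omega$.*
3. *$M$ is not bounded from $H^1(\mathbb R^2)$ to $L^{1,\infty}(\mathbb R^2)$.*

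For this curve, $M$ is bounded on every $L^p$ with $p>1$ and has weak type $L\log L$. Part 3 shows that polynomial Fourier decay does not imply the Hardy space endpoint bound either. We do not know whether the exponent $1/3$ can be raised.

### 3.3. Convex bodies in high dimension

Now let $\sigma$ be the uniform distribution on a symmetric convex body $B\subset\mathbb R^d$, so that $M$ is the lacunary Hardy–Littlewood operator of $B$. Its weak type $(1,1)$ constant $W(B)$ is finite, and the question is how it depends on $d$.

The $L^p$ norms of this operator are bounded independently of $d$ and $B$ for each $p>1$ [Bourgain (1986), Carbery (1986)]. Menárguez and Soria (1992) proved that $W(B)\le C\log d$, the lacunary counterpart of the $O(d\log d)$ bound of Stein and Strömberg (1983). Naor and Tao (2010) showed that the logarithmic bound is sharp in a class of metric measure spaces, but their examples are not normed spaces. The lower bounds for cubes of Aldaz (2011), Aubrun (2009) and Iakovlev and Strömberg (2013) concern the supremum over all radii. So does the recent $O(\sqrt d\log d)$ upper bound of Spector and Stockdale (2026) for Euclidean balls.

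**Theorem 3.2.** *There is an absolute constant $c>0$ such that, for every $d\ge2$, some symmetric convex body $B\subset\mathbb R^d$ has $W(B)\ge c\log d$. Hence $\sup_BW(B)$ is of exact order $\log d$.*

## 4. Proofs

A function or set is called periodic if it is invariant under some lattice of full rank. We write $\langle f\rangle$ for the mean of a periodic function and $\langle E\rangle$ for the density of a periodic set. Constants $c,C$ may change from line to line and never depend on $J$.

We pass between periodic and integrable functions by truncation. If $f$ is bounded and periodic and $Q$ is a large cube, then, for finitely many given $j$, $A_j(f1_Q)=A_jf$ on $Q$ outside a boundary layer of bounded width. Thus a weak type inequality on $\mathbb R^d$ implies the same inequality for densities and means.

### 4.1. Proof of Theorem 2.1

The first lemma is the second moment bound for an average of likelihood ratios, as in Lemma 4.1 of Armstrong (2015), in the form that we need.

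**Lemma 4.1.** *Let $E_1,\dots,E_m$ be events of common probability $p>0$, with $P(E_i\cap E_j)\le2p^2$ for $i\ne j$. Then*
$$
P(E_1\cup\dots\cup E_m)\ge \frac{mp}{1+2mp}.
$$

*Proof.* The average $\bar L$ of the likelihood ratios $1_{E_i}/p$ has mean one and satisfies $E\bar L^2\le 1/(mp)+2$. By Cauchy–Schwarz, $P(\bar L>0)\ge1/E\bar L^2$. ∎

**Lemma 4.2.** *Let $\beta>0$. Suppose that there are periodic Borel functions $f_i$ with $0\le f_i\le H_i$ and $\langle f_i\rangle=1$, finite sets $\mathcal J_i\subset\mathbb Z$ and numbers $\lambda_i>0$ such that*
$$
\Big\langle\Big\{\max_{j\in\mathcal J_i}A_jf_i\ge\lambda_i\Big\}\Big\rangle\ge\beta,\qquad \frac{\omega(H_i)}{\lambda_i}\to0. \tag{4}
$$
*Then $M$ does not have weak type $\omega$.*

*Proof.* Put $\varepsilon_i=(\omega(H_i)/\lambda_i)^{1/2}$ and $F_i=f_i/(\varepsilon_i\lambda_i)$. For large $i$ we have $\varepsilon_i\lambda_i\ge1$, so $F_i\le H_i$ and
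$$
\langle F_i\,\omega(F_i)\rangle\le\varepsilon_i,\qquad \Big\langle\Big\{\max_{j\in\mathcal J_i}A_jF_i\ge1/\varepsilon_i\Big\}\Big\rangle\ge\beta. \tag{5}
$$
After truncation, this contradicts (3). ∎

The main step is to construct a periodic function that is of size $J$ on a set of measure about $1/J$ and has small Fourier coefficients. We use the following theorem of Spencer (1985). There is an absolute constant $K_0$ such that every real $n\times n$ matrix $T$ with entries in $[-1,1]$ admits a vector $s\in\{-1,1\}^n$ with $\|Ts\|_\infty\le K_0\sqrt n$.

**Lemma 4.3.** *Let $0<a\le d/2$. There are constants $c_1,C_1>0$ such that, for every large integer $J$, there are a smooth function $g$ on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and a number $N\ge1$ with*
$$
0\le g\le J,\qquad \int g\le2,\qquad\int g^2\ge c_1J, \tag{6}
$$
$$
|\hat g(m)|\le C_1(2^J|m|)^{-a}\qquad\text{for }m\in\mathbb Z^d\setminus\{0\}, \tag{7}
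$$
$$
|\nabla g|\le N,\qquad\omega_a(N)\le C_1J. \tag{8}
$$

*Proof.* **The case $a<d/2$.** Fix an integer $b$ with $b(d/2-a)>a$, and let $n=2^{bJ}$. Let $X_k$, $k\in(\mathbb Z/n\mathbb Z)^d$, be independent Bernoulli variables of mean $1/J$, and put
$$
S(m)=\sum_k(X_k-1/J)e^{-2\pi ik\cdot m/n}.
$$
By Hoeffding's inequality and a union bound over the $n^d$ residue classes of $m$, some outcome has $|S(m)|\le C\sqrt{n^d\log n}$ for all $m$. Fix this outcome.

Choose a nonnegative $\varphi\in C_c^\infty(\mathbb R^d)$ with $\sum_{k\in\mathbb Z^d}\varphi(x-k)=1$. Extend $X_k$ periodically, and let
$$
g(x)=J\sum_{k\in\mathbb Z^d}X_k\,\varphi(nx-k).
$$
Then $0\le g\le J$ and $|\nabla g|\le CJn$, which gives (8).

The $m$th Fourier coefficient of $g-1$ is $Jn^{-d}\hat\varphi(m/n)S(m)$. Taking $m=0$ shows that $\int g\to1$ as $J\to\infty$. For $m\ne0$, the bound $|\hat\varphi(m/n)|\le C(n/|m|)^a$ gives
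$$
|\hat g(m)|\le CJn^{a-d/2}\sqrt{\log n}\,|m|^{-a},
$$
and (7) follows from the choice of $b$. Finally, dropping the nonnegative cross terms gives $\int g^2\ge J\|\varphi\|_2^2\int g$. This proves (6).

**The case $a=d/2$.** Let $\varepsilon=2^{-Jd/2}$. Fix a nonzero real $\psi\in C_c^\infty((0,1)^d)$ with $\int\psi=0$ and $|\psi|\le1$. Starting from $g_0=1$, we define $g_l=g_{l-1}+\Delta_l$ as follows.

Let $\mathcal K_l$ be the set of $k\in\{0,\dots,2^l-1\}^d$ such that $\varepsilon\le g_{l-1}\le J-\varepsilon$ throughout the cube $2^{-l}(k+[0,1]^d)$. On the unit cube, put
$$
\Delta_l(x)=\varepsilon\sum_{k\in\mathcal K_l}s_k\,\psi(2^lx-k),\qquad s_k\in\{-1,1\}.
$$
We choose the signs so that
$$
\Big|\sum_{k\in\mathcal K_l}s_ke^{-2\pi ik\cdot m/2^l}\Big|\le2K_0\,2^{ld/2}\quad\text{for all }m\in\mathbb Z^d,\qquad \int g_{l-1}\Delta_l\ge0. \tag{9}
$$
The real and imaginary parts in the first condition are $2\cdot2^{ld}$ linear forms in at most $2^{ld}$ variables. Spencer's theorem, applied after padding with zero columns, provides signs satisfying that condition. Reversing all the signs if necessary gives the second.

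By construction, $0\le g_l\le J$, $\int g_l=1$ and $|\nabla g_l|\le\varepsilon2^{l+1}\|\nabla\psi\|_\infty$. For large $J$, we have $\varepsilon\le1/8$, and $g_{l-1}$ oscillates by at most $1/8$ on each cube of side $2^{-l}$.

Suppose that $\int g_{l-1}^2<J/4$. The integral of $g_{l-1}$ over $\{g_{l-1}<1/4\}$ is at most $1/4$, and its integral over $\{g_{l-1}>J/2\}$ is at most $1/2$. Hence $\{1/4\le g_{l-1}\le J/2\}$ has measure at least $1/(2J)$. Every cube that meets this set has its index in $\mathcal K_l$. By (9),
$$
\int g_l^2\ge\int g_{l-1}^2+\int\Delta_l^2\ge\int g_{l-1}^2+\frac{\varepsilon^2\|\psi\|_2^2}{2J}.
$$
It follows that $\int g_L^2\ge J/4$ for some $L\le CJ^22^{Jd}$. Take $g=g_L$ and $N=2^L$. Then (6) and (8) hold.

For $m\neq 0$, (9) and the rapid decay of $\hat\psi$ give
$$
|\hat g(m)|\le C\varepsilon\sum_{l\ge1}2^{-ld/2}(1+2^{-l}|m|)^{-d}\le C\varepsilon|m|^{-d/2},
$$
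which is (7). ∎

We now turn $g$ into a measure. Fix a nonnegative $\chi\in C_c^\infty(\mathbb R^d)$ with $\chi\ge1$ on $[0,1]^d$. For $u\in\mathbb T^d$, let
$$
d\sigma_{J,u}(y)=\chi(y)\,g(2^Jy+u)\,dy.
$$
We have $1+|\xi|\le(1+2^J|m|)(1+|\xi-2^Jm|)$ for every $m$. Together with (6), (7) and the rapid decay of $\hat\chi$, this gives
$$
|\hat\sigma_{J,u}(\xi)|\le C\sum_{m\in\mathbb Z^d}(1+2^J|m|)^{-a}|\hat\chi(\xi-2^Jm)|\le C(1+|\xi|)^{-a}, \tag{10}
$$
uniformly in $J$ and $u$.

Let $\delta=(2\sqrt d\,2^JN)^{-1}$ and $H_J=(2\delta)^{-d}$. Let $f_J$ equal $H_J$ on $\mathbb Z^d+[-\delta,\delta]^d$ and zero elsewhere. Then $\langle f_J\rangle=1$, and $\omega_a(H_J)\le CJ$ by (8).

For $0\le j<J$, the map $y\mapsto2^jy$ preserves Haar measure on $\mathbb T^d$. Therefore
$$
\int f_J(x-2^jy)\,d\sigma_{J,u}(y)\ge\int_{\mathbb T^d}f_J(x-z)\,g(2^{J-j}z+u)\,dz\ge g(2^{J-j}x+u)-\tfrac12, \tag{11}
$$
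where the last step uses $|\nabla g|\le N$. Thus the $J$ scales are equally strong.

Let $x$ and $u$ be independent and uniform on $\mathbb T^d$, and consider the events
$$
E_j=\{g(2^{J-j}x+u)\ge c_1J/4\},\qquad 0\le j<J.
$$
They have a common probability $p$. By (6), $c_1J\le\int g^2\le c_1J/2+J^2p$, so $Jp\ge c_1/2$. They are also pairwise independent, since for $i\ne i'$ the map $(x,u)\mapsto(2^ix+u,2^{i'}x+u)$ is a surjective endomorphism of $\mathbb T^{2d}$.

By Lemma 4.1 and Fubini's theorem, there is a $u=u_J$ for which the union of the $E_j$ has measure at least some $\beta>0$ in $x$, where $\beta$ does not depend on $J$. On this union, the left side of (11) is at least $c_1J/8$ for some $j$, provided $J$ is large.

Since $H_J\to\infty$ and $\omega=o(\omega_a)$, we have $\omega(H_J)=o(J)$. Choose $J_i$ with $\omega(H_{J_i})\le4^{-i}J_i$, and let $\sigma$ be the probability measure proportional to
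$$
\sum_{i\ge1}2^{-i}\sigma_{J_i,u_{J_i}}.
$$
It satisfies (2) by (10). The functions $f_{J_i}$ satisfy (4) with $\lambda_i=c2^{-i}J_i$, and Lemma 4.2 completes the proof. ∎

### 4.2. Proof of Theorem 2.2

By monotone convergence, we may assume that $f\ge0$ is bounded with compact support. Let $\sigma$ be supported in $[-R,R]^d$, where $R\ge1$.

The Calderón–Zygmund decomposition gives disjoint dyadic cubes $Q$ with $|Q|<\int_Qf\le2^d|Q|$ and $f\le1$ almost everywhere off their union. Let $\Omega$ be the union of the concentric dilates $(2R+1)Q$. Then $|\Omega|\le C\|f\|_1$. Off $\Omega$, cubes of side at least $2^j$ contribute nothing to $A_jf$.

For $s\ge1$, define the truncation levels
$$
\tau_s=\begin{cases}2^{as},&a<d/2,\\ \exp(2^{as}),&a=d/2,\\ \infty,&a>d/2.\end{cases}
$$
In each case, $\#\{s:\tau_s<t\}\le C\omega_a(t)$.

Let $m_{Q,s}\le2^d$ be the average of $f1_{\{f\le\tau_s\}}$ over $Q$, and put $b_{Q,s}=(f1_{\{f\le\tau_s\}}-m_{Q,s})1_Q$. Then
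$$
\int b_{Q,s}=0,\qquad\|b_{Q,s}\|_1\le2\int_Qf\le C|Q|,\qquad\|b_{Q,s}\|_\infty\le\tau_s. \tag{12}
$$
Let $B_{j,s}$ be the sum of $b_{Q,s}$ over the cubes of side $2^{j-s}$, and let $U_{j,s}$ be the sum of $f1_{\{f>\tau_s\}}1_Q$ over the same cubes. Almost everywhere off $\Omega$,
$$
Mf\le2^d+\sum_{j,s}A_jU_{j,s}+\sum_s\Big(\sum_j|A_jB_{j,s}|^2\Big)^{1/2}. \tag{13}
$$
The middle term has $L^1$ norm at most $\int f\cdot\#\{s:\tau_s<f\}\le C\int f\,\omega_a(f)$.

We claim that, for some $\kappa>0$,
$$
\|A_jB_{j,s}\|_2^2\le C2^{-\kappa s}\|B_{j,s}\|_1. \tag{14}
$$
Since $\sum_j\|B_{j,s}\|_1\le2\|f\|_1$, this bounds the $L^2$ norm of the last term in (13) by $C\|f\|_1^{1/2}$. The theorem then follows from Chebyshev's inequality.

To prove (14), rescale so that $j=0$, and write $B=B_{0,s}$. Choose $\phi\in C_c^\infty$ with $|\hat\phi|\ge1$ on the unit ball, and let $\phi_l=2^{ld}\phi(2^l\cdot)$. By (2) and Plancherel's theorem,
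$$
\|A_0B\|_2^2\le C\sum_{l\ge0}2^{-2al}\|\phi_l*B\|_2^2\le C\sum_{l\ge0}2^{-2al}\|\phi_l*B\|_1\|\phi_l*B\|_\infty.
$$
The cancellation in (12) gives $\|\phi_l*B\|_1\le C\min(1,2^{l-s})\|B\|_1$.

If $l\le s$, the cubes that meet a translate of the support of $\phi_l$ have total volume $O(2^{-ld})$, so $\|\phi_l*B\|_\infty\le C$. If $l>s$, there are $O(1)$ such cubes, so $\|\phi_l*B\|_\infty\le C\min(\tau_s,2^{(l-s)d})$. Hence
$$
\|A_0B\|_2^2\le C\|B\|_1\Big[(s+1)2^{-\min(2a,1)s}+2^{-2as}\sum_{k\ge1}2^{-2ak}\min(\tau_s,2^{kd})\Big].
$$
The sum over $k$ is $O(\tau_s)$ if $a<d/2$, is $O(1+\log\tau_s)$ if $a=d/2$, and is $O(1)$ if $a>d/2$. In every case it is $O(2^{as})$, which proves (14). ∎

### 4.3. Proof of Corollary 3.1

Convergence holds for continuous functions $\phi$ of compact support. Let $\Phi(t)=t\,\omega_a(t)$, and note that $\Phi(2t)\le C\Phi(t)$. For each $\lambda>0$, we can therefore make $\int\Phi(|f-\phi|/\lambda)$ arbitrarily small by truncating $f$ and then approximating it boundedly in $L^1$. Theorem 2.2, applied to $|f-\phi|/\lambda$, gives the first assertion.

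For the second, take the functions $F_i$ in (5), and pass to a subsequence with $\sum\varepsilon_i<\infty$. Let $G_i$ be the periodic set in (5). If $\phi$ is bounded and periodic and $D\subset[0,1]^d$ is measurable, then $\int_D\phi(2^mx)\,dx\to|D|\langle\phi\rangle$ as $m\to\infty$. We may thus choose integers $m_i\ge i+\max\mathcal J_i$ inductively so that:

- the integral of $F_i(2^{m_i}x)\,\omega(F_i(2^{m_i}x))$ over $[0,1]^d$ is at most $2\varepsilon_i$;
- the set $2^{-m_i}G_i$ covers at least a fraction $\beta/2$ of each atom of the partition of $[0,1]^d$ generated by the earlier sets.

By the second property, the points that miss $r$ consecutive sets have measure at most $(1-\beta/2)^r$. So almost every point of the cube lies in infinitely many of them.

Let $f=1_{[0,1]^d}\sup_iF_i(2^{m_i}\cdot)$. Then $\int f\,\omega(f)\le2\sum\varepsilon_i$. If $x$ is interior to the cube, $i$ is large and $x\in2^{-m_i}G_i$, then for some $j\in\mathcal J_i$,
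$$
A_{j-m_i}f(x)\ge A_jF_i(2^{m_i}x)\ge1/\varepsilon_i.
$$
Since $j-m_i\le-i$, the result follows. ∎

### 4.4. Proof of Theorem 3.1

The curve will contain many nearly flat pieces whose slopes are directions of a single lattice.

**The curve.** For each $m\ge1$, let $J=J_m\ge5$ be an integer to be chosen later. Suppressing the index $m$, put
$$
\ell=4^{-m},\qquad h=2^{-mJ},\qquad K=\ell/h,\qquad p=\frac1{KJ},\qquad\eta=p2^{-J},\qquad v=\frac{\ell h^2}{4}.
$$
Both $K$ and $1/v$ are integers. Fix a smooth $1$-periodic function $\psi$ of mean one such that $0\le\psi\le3$, $\psi=0$ on $[1/4,3/4]$ and $\psi=1$ near $0$.

Define $\gamma$ on $[0,1]$ by $\gamma(0)=\gamma'(0)=0$ and
$$
\gamma''(t)=\ell\,\big(\eta+(1-\eta)\psi(t/h)\big)\qquad\text{for }t\in[\ell,2\ell].
$$
On $[2\ell,4\ell]$, let $\gamma''$ rise smoothly from $\ell$ to $4\ell$, and be constant near both ends. Then $\gamma''$ is smooth and positive on $(0,1]$, and $\gamma''(t)\le3t$.

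Extend $\gamma$ evenly to $[-1,1]$. Close its graph smoothly by a symmetric arc of positive curvature that reaches above height one. Finally, translate the curve vertically by a number $u\in(-1,0)$, also to be chosen. The resulting curve has the stated regularity and encloses the origin. Its normalized arclength measure $\sigma$ is at least $c_0\,dt$ on $\{(t,\gamma(t)+u)\}$, for some $c_0>0$.

**Fourier decay.** Fix $\epsilon>0$. We first show that
$$
\gamma'(t)-\gamma'(t-r)\ge c_\epsilon r^{2+\epsilon}\qquad\text{for }0<r\le t\le1. \tag{15}
$$
The interval $[t-r/2,t]$ contains an interval $I$ of length $r/4$ that lies in a single piece $[\ell,2\ell]$ or $[2\ell,4\ell]$, and $\ell\ge r/8$ for that piece. There are three cases.

- If $I\subset[2\ell,4\ell]$, then $\int_I\gamma''\ge\ell r/4$.
- If $I\subset[\ell,2\ell]$ and $r/4\ge h$, then $I$ contains at least $r/(8h)$ full periods, so $\int_I\gamma''\ge\ell r/8$.
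- If $I\subset[\ell,2\ell]$ and $r/4<h$, we use $\gamma''\ge\ell\eta=h^{1+1/m}/J\ge c_\epsilon h^{1+\epsilon}$. The last inequality is uniform in $m$ because $J\le\log_2(1/h)$.

Each case gives (15).

Now consider the phase $\Psi(t)=\xi_1t+\xi_2\gamma(t)$ on $[0,1]$. Its derivative is monotone. If $|\xi_1|\ge3|\xi_2|$, then $|\Psi'|\ge c|\xi|$, and van der Corput's lemma bounds the contribution of this arc to $\hat\sigma(\xi)$ by $C/|\xi|$.

Otherwise, (15) shows that $\{|\Psi'|\le T\}$ is an interval of length at most $C(T/|\xi|)^{1/(2+\epsilon)}$. Its complement contributes $O(1/T)$, again by van der Corput's lemma. Taking $T=|\xi|^{1/(3+\epsilon)}$ gives the bound $C|\xi|^{-1/(3+\epsilon)}$. The reflected arc is treated in the same way, and the closing arc contributes $O(|\xi|^{-1/2})$. This proves part 1.

**The test functions.** Fix $m$. For $0\le i<K$, let
$$
T_i=\big[\ell+(i+\tfrac14)h,\ \ell+(i+\tfrac34)h\big].
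$$
Let $s_it+b_i$ be the tangent line to $\gamma$ at the left endpoint of $T_i$. Then $s_i=s_0+i\ell h\in[0,1]$. Since $\gamma''=\ell\eta$ on $T_i$,
$$
|\gamma(t)-s_it-b_i|\le\eta v/2\qquad\text{for }t\in T_i. \tag{16}
$$

Let $\Lambda$ be the lattice generated by $(h/4)(1,s_0)$ and $(0,v)$. It is also generated by $(h/4)(1,s_i)$ and $(0,v)$, for each $i$. Hence
$$
\pi_i(x)=(x_2-s_ix_1)/v \pmod 1
$$
is well defined on $\mathbb R^2/\Lambda$. Under Haar measure, the $\pi_i$ are uniform and pairwise independent, because the slopes are distinct.

Let $P=[-2pv,2pv]^2$, whose translates by $\Lambda$ are disjoint. Put
$$
f=H1_{\Lambda+P},\qquad H=\frac{h}{64p^2v}.
$$
Then $\langle f\rangle=1$ and $\log H\le CmJ$.

For $0\le i<K$ and $0\le j<J$, let $E_{ij}$ be the event that $\pi_i(x)-2^j(b_i+u)/v$ is within $p/2$ of an integer. Suppose that $E_{ij}$ holds, and let $z=x-2^j(t,\gamma(t)+u)$ with $t\in T_i$. By (16), $z_2-s_iz_1$ is within $pv$ of $v\mathbb Z$. Therefore $z\in\Lambda+P$ whenever $z_1$ is within $pv$ of $(h/4)\mathbb Z$.

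As $t$ runs over $T_i$, the coordinate $z_1$ covers a whole number of periods $h/4$. So this happens on a set of $t$ of measure $4pv$, and
$$
A_jf(x)\ge4c_0pvH=\frac{c_0\ell J}{16}=:\lambda\qquad\text{on }E_{ij}. \tag{17}
$$

Let $x$ be uniform on $\mathbb R^2/\Lambda$ and let $u$ be independent and uniform on $(-1,0)$. Each $E_{ij}$ has probability $p$. Events with different $i$ are independent because the $\pi_i$ are. Events with the same $i$ and $j\neq j'$ are independent because $(2^j-2^{j'})u/v$ is uniform modulo one.

Since $KJp=1$, Lemma 4.1 shows that the union of the $E_{ij}$ has probability at least $1/3$. Thus, for a set of $u$ of measure at least $1/5$, the union has density at least $1/6$ in $x$. Some $u$ belongs to these sets for infinitely many $m$. We fix this $u$ and consider only these $m$.

The preceding steps hold for any choice of the $J_m$. Because $\omega(t)=o(\log t)$ and $\log H\le CmJ$, we can choose them at the outset so that
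$$
\frac{\omega(H)}{\ell J}\to0\qquad\text{and}\qquad\ell^3J\to\infty\qquad\text{as }m\to\infty.
$$
Part 2 now follows from (17) and Lemma 4.2.

**The Hardy space.** We subtract a small translate of $f$. Let $n=\lceil10^4/(c_0\ell)\rceil$, so that $n\le J$ for large $m$, and let $w_k=(0,kpv)$ for $1\le k\le n$. Put
$$
E_j=\bigcup_iE_{ij},\qquad D_j=\{A_jf>\lambda/2\}.
$$
Markov's inequality gives $\langle D_j\rangle\le2/\lambda$.

For fixed $i$ and $j$, the sets $E_{ij}+w_k$ are disjoint up to null sets. Their union has density $np$ and is determined by $\pi_i$. Let $S_j$ be the sum over $i$ of the indicators of these unions. Then $\langle S_j\rangle=n/J\le1$, and pairwise independence gives $\langle S_j^2\rangle\le2n/J$. By Cauchy–Schwarz,
$$
\frac1n\sum_{k=1}^n\sum_{j=0}^{J-1}\langle(E_j+w_k)\cap D_j\rangle\le\frac1n\sum_j\langle S_j1_{D_j}\rangle\le2\sqrt{\frac{J}{n\lambda}}\le\frac1{12}.
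$$
Hence, for some $k$, the function $F=f-f(\cdot+w_k)$ satisfies $\max_{0\le j<J}A_jF\ge\lambda/2$ on a set of density at least $1/6-1/12$.

The function $F$ is the sum of the $\Lambda$-translates of $H(1_P-1_{P-w_k})$. Each translate has mean zero, is bounded by $H$ and is supported in a square of side $(n+4)pv$. It is therefore a multiple of an atom, with $H^1$ norm at most $Cn^2H|P|$. Note that $H|P|$ is the covolume of $\Lambda$.

Keeping the translates in a large square $Q$ gives a function of $H^1$ norm at most $Cn^2|Q|$. Its maximal function is at least $\lambda/2$ on a set of measure at least $|Q|/13$. Since $\lambda/n^2\ge c\ell^3J\to\infty$, part 3 follows. ∎

### 4.5. Proof of Theorem 3.2

Since $W(B)\ge1$ for every $B$, we may assume that $d$ is large. We repeat the argument of (11), with a periodic factor that is flat enough to preserve convexity. Let
$$
n=\lfloor d^{1/3}\rfloor,\qquad q=d-n,\qquad J=\lfloor\tfrac1{20}\log_2n\rfloor,\qquad Z(x)=\sqrt{2/n}\,\sum_{i=1}^n\cos(2\pi x_i).
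$$
Let $\theta$ be the number that a standard normal variable exceeds with probability $1/J$.

We use the Berry–Esseen theorem in the following form [Bentkus (2003)]. Take $n$ i.i.d. centered vectors in $\mathbb R$ or $\mathbb R^2$ with identity covariance, bounded by an absolute constant. Their normalized sum assigns to every convex set the standard Gaussian probability of that set, up to an error $O(n^{-1/2})$.

For $x$ uniform on $\mathbb T^n$, consider the events
$$
E_j=\{Z(2^{2J-j}x)\ge\theta\},\qquad J\le j<2J.
$$
They have a common probability $p=1/J+O(n^{-1/2})$. Cosines of different frequencies are orthogonal, so $P(E_j\cap E_{j'})=J^{-2}+O(n^{-1/2})$ for $j\ne j'$. Lemma 4.1 gives
$$
P\Big(\bigcup_jE_j\Big)\ge\frac13-o(1). \tag{18}
$$

Define a function on $\mathbb R^n$ by
$$
V(y)=\pi|y|^2+J^2\big(\theta-1/J-Z(4^Jy)\big)_+.
$$
The Hessian of $J^2Z(4^Jy)$ is diagonal, with entries $O(J^216^Jn^{-1/2})=o(1)$. Thus $V$ is the maximum of two even convex functions, and
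$$
B=\{(y,w)\in\mathbb R^n\times\mathbb R^q:\ |w|+V(y)/q\le1\}
$$
is a symmetric convex body in $\mathbb R^d$.

We next bound its marginal density from below. If $Y$ has density $e^{-\pi|y|^2}$, the density of $2^jY$ modulo $\mathbb Z^n$ is
$$
\prod_{i=1}^n\sum_{k\in\mathbb Z}e^{-\pi4^jk^2}\cos(2\pi kz_i).
$$
For $j\ge J$ this lies between $1/2$ and $2$, because $ne^{-\pi4^J}\to0$. Using this with $j=2J$, and then the Berry–Esseen bound, we get
$$
\int e^{-V}\le2\big[P(Z\ge\theta-2/J)+e^{-J}\big]\le4/J.
$$

Under the uniform distribution on $B$, the density $\rho$ of $y$ is proportional to $(1-V/q)_+^q$. This function is at most $e^{-V}$ everywhere. It is at least $e^{-V}/2$ where $V\le\pi n$, since $n^2/q\to0$. Therefore
$$
\rho(y)\ge\frac J8\,e^{-\pi|y|^2}\qquad\text{if }Z(4^Jy)\ge\theta-1/J\text{ and }|y|^2\le n. \tag{19}
$$

Let $f\ge0$ be a bounded $\mathbb Z^n$-periodic function of mean one. Take its support so close to $\mathbb Z^n$ that $f(x-z)\ne0$ implies $|Z(2^iz)-Z(2^ix)|\le1/J$ for all $1\le i\le J$. Regard $f$ as a function on $\mathbb R^d$ that does not depend on $w$. Put
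$$
R_j(x)=\int_{|y|^2>n}f(x-2^jy)e^{-\pi|y|^2}dy.
$$
By Chebyshev's inequality, $\langle R_j\rangle=P(|Y|^2>n)\le1/n$.

For $x\in E_j$, (19) and the lower bound $1/2$ on the periodized Gaussian density give
$$
A_jf(x)\ge\frac J8\Big(\frac12-R_j(x)\Big).
$$
The set where some $R_j$ exceeds $1/4$ has density at most $4J/n$. By (18), $\max_{J\le j<2J}A_jf\ge J/32$ on a set of density at least $1/4$. Truncation now gives $W(B)\ge J/128\ge c\log d$. The matching upper bound is the theorem of Menárguez and Soria (1992) stated in Section 3.3. ∎
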